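\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rH}{\widetilde{H}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[The vanishing threshold for random flag complexes]{An elementary proof of the sharp vanishing threshold for random flag complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kahle located the sharp threshold at which the $k$th rational cohomology of the random flag complex $X(n,p)$ vanishes, using Garland's method and a spectral gap theorem for random graphs. We give a short proof that involves no eigenvalues. It uses the Mayer--Vietoris sequence, dimension counting, and the inequalities of Markov and Chebyshev, and it works over every field. A brief additional argument treats integer coefficients and proves Kahle's bouquet-of-spheres conjecture.
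\end{abstract}

\maketitle

\section{Introduction}

In the random graph $G(n,p)$, each pair from $[n]=\{1,\dots,n\}$ is an edge with probability $p=p(n)$, independently of the other pairs. An event holds \emph{with high probability (w.h.p.)} if its probability tends to $1$ as $n\to\infty$. Erd\H{o}s and R\'enyi \cite{ER} showed that connectivity has a sharp threshold: the graph is w.h.p.\ connected when $np\ge(1+\epsilon)\log n$, and w.h.p.\ disconnected when $np\le(1-\epsilon)\log n$.

The \emph{flag complex} of a graph has the cliques of the graph as its faces, and $X(n,p)$ denotes the flag complex of $G(n,p)$. Our subject is the following higher-dimensional form of the Erd\H{o}s--R\'enyi theorem. The case $\F=\Q$ is Kahle's main theorem \cite[Theorem 1.1]{Kahle14}.

\begin{theorem}\label{thm:main}
Fix $k\ge1$, $\epsilon>0$ and a field $\F$, and let $X\sim X(n,p)$.
\begin{enumerate}
\item W.h.p.\ $H^k(X,\F)=0$, provided that
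$$p\ge\left(\frac{(\frac k2+1+\epsilon)\log n}{n}\right)^{1/(k+1)}.$$
\item W.h.p.\ $H^k(X,\F)\ne0$, provided that
$$\left(\frac{k+1+\epsilon}{n}\right)^{1/k}\le p\le\left(\frac{(\frac k2+1-\epsilon)\log n}{n}\right)^{1/(k+1)}.$$
\end{enumerate}
\end{theorem}

Over a field, cohomology is dual to homology, so we work with homology.

The idea for part (1) is to hold back a small fraction of the vertices and add them one at a time. A new vertex kills every cycle in its neighborhood. Induction on $k$ shows that this neighborhood is large enough to complete each $k$-face to a cycle, and that these cycles span the homology. We choose a basis among them. Each of the corresponding faces falls into the neighborhood with probability of order $p^{k+1}$, so the expected dimension of the homology decays geometrically. For part (2), we show by counting that some maximal $k$-face lies in a cycle.

\subsection{Earlier work}

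Kahle's proof of part (1) applies the cohomology vanishing theorem of Garland \cite{Garland} and Ballmann--\'Swi\k{a}tkowski \cite{BS}. Its hypothesis is checked in every link with the spectral gap theorem of Hoffman, Kahle and Paquette \cite{HKPgap}, which rests on the Kahn--Szemer\'edi method. His proof of part (2) uses both theorems again, together with the Wielandt--Hoffman inequality. None of these results is needed here. From \cite{Kahle14} we keep the use of maximal $k$-faces as the obstruction, the second moment count of those faces, and a comparison of face numbers at the sparse end of the range.

Garland's method requires characteristic zero. DeMarco, Hamm and Kahn \cite{DHK} obtained the sharp threshold for $k=1$ over $\Z/2$. Recently Mehta \cite{Mehta} proved that integer homology vanishes in degree $1$ for $p\ge n^{-1/2+\epsilon}$, and in degree $k\ge2$ for $p\ge n^{-2/(4k-1)+\epsilon}$. His work takes the spectral results as input, but in outline it is the closest to ours. It also adds vertices by Mayer--Vietoris, kills classes with reserved vertices, and inducts through common neighborhoods, a device that goes back to \cite{Kahle09}.

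Several other ideas are borrowed. Hoffman, Kahle and Paquette \cite{HKPint} tracked the dimension of homology under random additions in the Linial--Meshulam model. The operator $c$ in Lemma \ref{lem:sample} is the classical acyclic carrier construction, familiar as a ``cone'' in work on coboundary expansion \cite{Gromov,LMM}. The random set $D$ in that lemma is suggested by rate bounds for locally recoverable codes \cite{TB}. What appears to be new is Lemma \ref{lem:sample} itself, which samples a basis of faces chosen after part of the neighborhood has been revealed.

\medskip

Section \ref{sec:cliques} counts maximal cliques. Sections \ref{sec:vanish} and \ref{sec:nonvanish} prove parts (1) and (2) of Theorem \ref{thm:main}, independently of each other. Section \ref{sec:comments} discusses integer coefficients and is not needed for the theorem.

\section{Preliminary counts of cliques}\label{sec:cliques}

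Throughout the paper we write
$$q=p^{k+1},\qquad d=nq.$$
Let $f_j$ be the number of $j$-dimensional faces of a complex, and let $N$ be the number of maximal $k$-faces of $X$. The next lemma is used only in Section \ref{sec:nonvanish}.

\begin{lemma}\label{lem:count}
For $p$ as in part (2) of Theorem \ref{thm:main}, both $N/\E N$ and $f_{k-1}/\E f_{k-1}$ tend to $1$ in probability.
\end{lemma}

\begin{proof}
In this range $p\to0$, $npq\to0$ and $np^{k/2}\ge\sqrt n$. We have
$$\E N=\binom n{k+1}p^{\binom{k+1}2}(1-q)^{n-k-1}
=\Theta\big((np^{k/2})^{k+1}e^{-d}\big)=\Theta\big(n^{k/2+1}d^{k/2}e^{-d}\big).$$
This tends to infinity, by the first estimate when $d\le1$ and by the second when $1\le d\le(k/2+1-\epsilon)\log n$.

Take two $(k+1)$-sets that share $i\le k$ vertices. A vertex outside their union is a common neighbor of neither set with probability $1-2q+p^{2k+2-i}\le1-2q+pq$. So both sets are maximal faces with probability at most
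$$p^{2\binom{k+1}2-\binom i2}(1-2q+pq)^{n-2k-2}=(1+o(1))\,p^{2\binom{k+1}2-\binom i2}e^{-2d}.$$
Such pairs make up a fraction $O(n^{-i})$ of all pairs, and therefore
$$\frac{\E N^2}{(\E N)^2}\le\frac1{\E N}+1+o(1)+\sum_{i=1}^kO\big((np^{(i-1)/2})^{-i}\big)=1+o(1).$$
Two $k$-sets that share $i$ vertices are both faces with probability $p^{2\binom k2-\binom i2}$, so the same sum over $i$ bounds $\E f_{k-1}^2/(\E f_{k-1})^2-1$. Now apply Chebyshev's inequality.
\end{proof}

\section{Vanishing cohomology}\label{sec:vanish}

Chains have coefficients in $\F$, the empty set is a face of dimension $-1$, and homology is reduced. A complex is \emph{$j$-acyclic} if $\rH_i=0$ for all $i\le j$. For $j=-1$ this says that it has a vertex, and for $j<-1$ it is no condition.

For a flag complex $Y$, let $Y[W]$ be the subcomplex induced on $W$. Let $\Gamma(\tau)$ be the set of vertices adjacent to every vertex of $\tau$, so that $\Gamma(\emptyset)$ is the whole vertex set. The star of a vertex $v$ is a cone that meets $Y-v$ in the link $L=Y[\Gamma(v)]$. Mayer--Vietoris therefore gives an exact sequence
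\begin{equation}\label{eq:mv}
\rH_i(Y-v)\longrightarrow\rH_i(Y)\longrightarrow\rH_{i-1}(L).
\end{equation}
A \emph{$\rho$-random} subset of a set contains each element independently with probability $\rho$.

\subsection{Homology carried by a random set of vertices}

Call a set $S$ of vertices a \emph{$j$-anchor} of $Y$ if $Y[S\cap\Gamma(\tau)]$ is $(j-|\tau|)$-acyclic for every face $\tau$ disjoint from $S$, including $\tau=\emptyset$. The following is a standard link argument.

\begin{lemma}\label{lem:anchor}
If $S$ is a $j$-anchor of $Y$, then $Y[W]$ is $j$-acyclic for every $W\supseteq S$.
\end{lemma}

\begin{proof}
Since $S$ is also a $j$-anchor of $Y[W]$, we may assume that $Y[W]=Y$. We induct on the number of vertices outside $S$, for all $j$ at once. If there are none, take $\tau=\emptyset$. Otherwise choose $v\notin S$. Then $S$ is a $j$-anchor of $Y-v$, and $S\cap\Gamma(v)$ is a $(j-1)$-anchor of the link of $v$. The induction hypothesis and \eqref{eq:mv} finish the proof.
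\end{proof}

The next lemma is the main step.

\begin{lemma}\label{lem:sample}
Let $k\ge0$, $M\ge1$ and $0<t\le1/M$. Let $Y$ be a flag complex with a $(k-1)$-anchor $S$, in which every $k$-face has at least $M$ common neighbors. Let $R_1,R_2$ be independent $t$-random sets of vertices. Then for every quotient $Q$ of $\rH_k(Y)$, the image of $\rH_k(Y[S\cup R_1\cup R_2])$ in $Q$ has expected dimension at least
$$\tfrac12Mt^{k+1}\dim Q.$$
\end{lemma}

\begin{proof}
We first define linear maps $c\colon C_j(Y)\to C_{j+1}(Y)$ for $j\le k-1$ such that, for each $j$-face $\tau$,
\begin{equation}\label{eq:cone}
\partial c\tau=\tau-c\partial\tau
\end{equation}
and $c\tau$ is a chain of $Y[S\cup\tau]$. If this has been done below dimension $j$, then $\tau-c\partial\tau$ is a cycle of $Y[S\cup\tau]$. By Lemma \ref{lem:anchor} it is the boundary of a chain there, which we take as $c\tau$.

For a $k$-chain $x$, let $\phi(x)\in Q$ be the class of the cycle $x-c\partial x$. The map $\phi$ sends each cycle to its own class, so it is onto and vanishes on boundaries. If $\sigma$ is a $k$-face, then $\phi(\sigma)$ is represented by a cycle of $Y[S\cup\sigma]$.

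Let $D$ be a $(1/M)$-random set of vertices, and let $Q_D$ be the span of the images under $\phi$ of the $k$-faces that meet $D$. A given $k$-face $\sigma$ has a common neighbor $v\in D$ with probability at least $1-(1-1/M)^M\ge1/2$. In that case $\phi(\sigma)\in Q_D$, because $\phi$ vanishes on the boundary of $\sigma\cup\{v\}$ and all the other faces in this boundary contain $v$. Applying this to $\dim Q$ faces whose images form a basis of $Q$, we get
$$\E\dim Q_D\ge\tfrac12\dim Q.$$

Given $D$, choose $k$-faces meeting $D$ whose images form a basis of $Q_D$. We may generate $R_1$ as an $Mt$-random subset of $D$. Each chosen face then lies in $R_1\cup R_2$ with conditional probability at least $Mt\cdot t^k$. Those that do give linearly independent elements of the image of $\rH_k(Y[S\cup R_1\cup R_2])$.
\end{proof}

\subsection{Adding the last vertices}

We prove a bound that holds for every $n$, so that it can be applied inductively to random subsets of the vertices.

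\begin{proposition}\label{prop:tail}
For each $k\ge-1$ and $0<\alpha<1$ there are $C,p_0>0$ such that, for all $n\ge0$ and $0<p\le p_0$,
$$\prob\big(X(n,p)\text{ is not $k$-acyclic}\big)\le Cp^{-\binom{k+2}2}(1-\alpha p^{k+1})^n.$$
\end{proposition}

\begin{proof}
We induct on $k$. For $k=-1$ the left side vanishes unless $n=0$, and $C=1$ works. For $k\ge0$ put
$$\gamma=(1-\alpha)/6,\qquad M=\lceil4\gamma^{-k-2}\rceil.$$
Take $p_0\le1/M$ so small that the proposition applies in all lower degrees with $1-\gamma$ in place of $\alpha$. Implied constants depend only on $k$ and $\gamma$. We may assume that $d\ge1$, since otherwise $(1-\alpha q)^n\ge1-\alpha$ and the bound is trivial. In particular $n\ge M$.

Suppose $T$ is a $\rho$-random subset of $\ell$ given vertices, independent of the edges among those vertices. Since $\E(1-x)^{|T|}=(1-\rho x)^\ell$, the induction hypothesis gives, for $-1\le i<k$,
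\begin{equation}\label{eq:ind}
\prob\big(X[T]\text{ is not $i$-acyclic}\big)=O\Big(p^{-\binom{i+2}2}e^{-(1-\gamma)\ell\rho p^{i+1}}\Big).
\end{equation}

Let $m=\lfloor(1-\gamma)n\rfloor$, and let $Y$ be the subcomplex of $X$ induced on $[m]$. We check that each of three conditions fails with probability $O(\delta)$, where
$$\delta=n^{k+1}p^{\binom{k+1}2}e^{-(1-4\gamma)d}=d^{k+1}p^{-\binom{k+2}2}e^{-(1-4\gamma)d}.$$

\smallskip
\noindent(a) \emph{Every $k$-face of $Y$ has at least $M$ common neighbors in $Y$.}

The number $Z$ of common neighbors of a given $(k+1)$-set is binomial, and
$$\prob(Z<M)\le\gamma^{-M}\E\gamma^Z=\gamma^{-M}\big(1-(1-\gamma)q\big)^{m-k-1}=O\big(e^{-(1-2\gamma)d}\big).$$
Multiplying by $\E f_k(Y)\le n^{k+1}p^{\binom{k+1}2}$ gives $O(\delta)$.

\smallskip
\noindent(b) \emph{For every $v>m$, the complex $X[\Gamma(v)\cap[v-1]]$ is $(k-1)$-acyclic.}

Use \eqref{eq:ind} with $i=k-1$, $\rho=p$ and $\ell=v-1\ge m$. The sum over $v$ is $O(\delta)$, since $np^{-\binom{k+1}2}=dp^{-\binom{k+2}2}$.

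\smallskip
\noindent(c) \emph{Given $Y$, a $(1-2\gamma)p$-random set $S\subseteq[m]$ is a $(k-1)$-anchor of $Y$ with probability at least $1/2$.}

Only faces $\tau$ with $j\le k$ vertices matter. Condition on $\tau$ being a face, and apply \eqref{eq:ind} to $T=S\cap\Gamma(\tau)$ with $i=k-1-j$, $\rho=(1-2\gamma)p^{j+1}$ and $\ell=m-j$. Over the choice of both $Y$ and $S$, the probability that $S$ is not an anchor is at most a constant times
$$\sum_{j=0}^kn^jp^{\binom j2-\binom{k+1-j}2}e^{-(1-4\gamma)d}
=\sum_{j=0}^kd^jp^{-j-\binom{k+1}2}e^{-(1-4\gamma)d}=O(\delta).$$
By Markov's inequality, (c) fails with probability $O(\delta)$.

\smallskip
Conditions (a) and (c) depend only on $Y$. Fix a $Y$ that satisfies them. The sets $T_v=\Gamma(v)\cap[m]$ for $v>m$ are independent $p$-random subsets of $[m]$. Put $Q_m=\rH_k(Y)$, and let $Q_v$ be the quotient of $Q_{v-1}$ by the image of $\rH_k(Y[T_v])$.

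We may generate $T_v$ so that it contains three independent random sets $S,R_1,R_2$ with densities $(1-2\gamma)p$, $\gamma p$ and $\gamma p$. By (c), and by Lemma \ref{lem:sample} with $t=\gamma p$,
\begin{equation}\label{eq:decay}
\E[\dim Q_v\mid T_{m+1},\dots,T_{v-1}]\le\big(1-\tfrac14M\gamma^{k+1}q\big)\dim Q_{v-1}.
\end{equation}
The factor is at most $e^{-q/\gamma}$ and there are at least $\gamma n$ steps, so $\E\dim Q_n\le e^{-d}f_k(Y)$. Averaging over $Y$, the probability that (a) and (c) hold but $Q_n\ne0$ is at most $\delta$.

The map $\rH_k(Y)\to\rH_k(X)$ factors through $Q_n$, because $Y[T_v]$ lies in the star of $v$. If (b) holds, then this map is onto by \eqref{eq:mv}. Hence $\prob(\rH_k(X)\ne0)=O(\delta)$. By \eqref{eq:ind} with $T=[n]$, the probability that $X$ is not $(k-1)$-acyclic is also $O(\delta)$.

Finally, $d^{k+1}=O(e^{\gamma d})$, and $e^{-(1-5\gamma)q}\le1-(1-5\gamma)q+q^2\le1-\alpha q$ because $q\le\gamma$. So $\delta=O\big(p^{-\binom{k+2}2}(1-\alpha q)^n\big)$, as required.
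\end{proof}

\begin{proof}[Proof of part (1) of Theorem \ref{thm:main}]
Choose $\alpha<1$ with $\alpha(k/2+1+\epsilon)>k/2+1$. Since $p^{k+1}\ge1/n$, we have $p^{-\binom{k+2}2}\le n^{k/2+1}$. If $p\le p_0$, then by Proposition \ref{prop:tail} the probability that $X$ is not $k$-acyclic is at most
$$Cn^{k/2+1-\alpha(k/2+1+\epsilon)}=o(1).$$

The case $p>p_0$ is easy and well known \cite{Kahle09}. For any fixed $r$, every $r$ vertices have a common neighbor, except with probability at most $n^r(1-p_0^r)^{n-r}=o(1)$. We can then solve \eqref{eq:cone} in all dimensions up to $k$, taking $c\tau$ to be the cone over $\tau-c\partial\tau$ from a common neighbor of its vertices. Indeed, by induction on dimension the number of those vertices is bounded in terms of $k$. Every cycle $z$ of dimension at most $k$ now equals $\partial cz$.
\end{proof}

\section{Non-vanishing cohomology}\label{sec:nonvanish}

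Call a $k$-face a \emph{bridge} if it occurs in no $k$-cycle. The boundaries of the bridges are linearly independent, so any complex has at most $f_{k-1}$ bridges. A maximal $k$-face occurs in no boundary. Hence $H_k(X)\ne0$ as soon as some maximal $k$-face is not a bridge.

\begin{proof}[Proof of part (2) of Theorem \ref{thm:main}]
Let $B$ be the number of maximal $k$-faces of $X$ that are bridges. We show that w.h.p.\ $B<N$. Put $r=\lceil p^{-k-1/2}\rceil$, so that $rq\to0$ and $rp^k\to\infty$. Passing to subsequences, we may assume that one of the following cases holds for all $n$.

\medskip
\noindent\emph{Case I: $n\le r$.} Here $nq\to0$, so
$$\frac{\E N}{\E f_{k-1}}=\frac{(n-k)p^k}{k+1}(1-q)^{n-k-1}\ge1+\frac{\epsilon}{k+1}-o(1).$$
By Lemma \ref{lem:count}, w.h.p.\ $N>f_{k-1}\ge B$.

\medskip
\noindent\emph{Case II: $n>r$.} Let $X'$ be the subcomplex induced on $[r]$, and let $\sigma=[k+1]$. By symmetry,
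$$\prob(\sigma\text{ is a bridge of }X')\le\frac{\E f_{k-1}(X')}{\binom r{k+1}}=\frac{k+1}{r-k}\,p^{\binom k2}.$$
If $\sigma$ is counted by $B$, then it is a bridge of $X'$ and has no common neighbor outside $[r]$. These two events are independent, so
$$\frac{\E B}{\E N}\le\frac{k+1}{r-k}\cdot\frac{p^{\binom k2}(1-q)^{n-r}}{p^{\binom{k+1}2}(1-q)^{n-k-1}}
\le\frac{k+1}{(r-k)p^k(1-q)^r}\longrightarrow0.$$
By Markov's inequality and Lemma \ref{lem:count}, w.h.p.\ $B<\frac12\E N<N$.
\end{proof}

\section{Comments}\label{sec:comments}

The spectral method also gives the threshold for property~(T) of $\pi_1(X)$ \cite[Theorem 1.2]{Kahle14}, about which our argument says nothing. On the other hand, our argument rules out torsion once it is combined with the prime-counting device of \cite{HKPint}.

\begin{theorem}\label{thm:Z}
For $p$ as in part (1) of Theorem \ref{thm:main}, w.h.p.\ $\rH_i(X,\Z)=0$ for all $i\le k$.
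\end{theorem}

\begin{proof}
It suffices to prove Proposition \ref{prop:tail} with acyclicity understood over $\Z$. The estimates for (a), (b) and (c) are unchanged, for any fixed $M$. By the universal coefficient theorem, these conditions imply their analogues over every field. It remains to show that the probability that they all hold while $\rH_k(X,\Z)\ne0$ is $O(\delta)$.

Since $1-\alpha q\ge e^{-q}$, the proposition is trivial unless $e^d\ge1/q$. So we may assume that $n=d/q\le e^{2d}$. Put $K=4k+5$, and this time take $M=\lceil12K\gamma^{-k-2}\rceil$. Split $\{m+1,\dots,n\}$ into two intervals, each of length at least $\gamma n/3$. Given $Y$ satisfying (a) and (c), a field $\F$, and one of the intervals, \eqref{eq:decay} shows that the vertices of that interval kill all of $\rH_k(Y,\F)$, except with probability at most $n^{k+1}e^{-Kd}$.

Let $X'$ be the subcomplex induced on $[m]$ and the first interval. Let $\mathcal P$ be the set of primes that divide the order of the torsion subgroup of $\rH_k(X',\Z)$. By the Smith normal form, this order divides any nonzero minor of largest size of the boundary matrix $\partial_{k+1}$. It is thus at most $(k+2)^{n^{k+1}/2}$ by Hadamard's inequality, and $|\mathcal P|=O(n^{k+1})$. Moreover $X'$ is independent of the sets $T_v$ for $v$ in the second interval.

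Use the first interval for $\Q$, and the second for all the fields $\F_\ell$ with $\ell\in\mathcal P$. The total failure probability is $O(n^{2k+2}e^{-Kd})=O(e^{-d})=O(\delta)$. If nothing fails and (b) holds, then $\rH_k(X',\Z)$ is finite, $\rH_k(X,\Z)$ is a quotient of it, and $\rH_k(X,\Z)\otimes\F_\ell=0$ for every $\ell\in\mathcal P$. Hence $\rH_k(X,\Z)=0$.
\end{proof}

This proves the bouquet-of-spheres conjecture \cite[Conjecture 5.2]{Kahle14}, by a reduction due to Malen \cite{Malen}. Mehta \cite{Mehta} had established the case $k=3$ with $p\ge n^{-2/7+\epsilon}$.

\begin{corollary}
Fix $k\ge3$ and $\epsilon>0$. For $n^{-1/k+\epsilon}\le p\le n^{-1/(k+1)-\epsilon}$, the complex $X(n,p)$ w.h.p.\ has the homotopy type of a bouquet of $k$-spheres.
\end{corollary}

\begin{proof}
W.h.p.\ $X$ is simply connected when $np^3\ge4\log n$ \cite[Theorem 3.4]{Kahle09}. W.h.p.\ it collapses to a complex of dimension at most $k$ when $p\le n^{-1/(k+1)-\epsilon}$ \cite[Theorem 1.1]{Malen}. By Theorem \ref{thm:Z} in degree $k-1$ and the Hurewicz theorem, it is w.h.p.\ $(k-1)$-connected. A $(k-1)$-connected complex of dimension at most $k$ is homotopy equivalent to a bouquet of $k$-spheres.
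\end{proof}

\end{document}
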